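# Global three-dimensional gravity water waves for data beyond L²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and scattering for 3D deep-water gravity waves, assuming only that the *free evolution* of the data is small in certain space-time norms. The data need not be small in, or even belong to, any L²-based space. The theorem covers random surfaces whose amplitude decays like $|x|^{-\alpha}$ with $\alpha>2/3$, and dispersed data of arbitrarily large critical norm. It also gives scattering for small data in unweighted Sobolev spaces.

## 1. Introduction

An irrotational fluid of infinite depth lies below the graph $x_3=h(t,x)$, $x\in\mathbb R^2$. Let $\psi$ be the trace of the velocity potential and $G=G(h)$ the Dirichlet–Neumann operator. The equations are

$$h_t=G\psi,\qquad \psi_t=-h-\tfrac12|\nabla\psi|^2+\frac{(G\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.\tag{1.1}$$

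Put $\Lambda=|D|^{1/2}$ and $U=h+i\Lambda\psi$. The linearized equation is $(\partial_t+i\Lambda)U=0$.

### Known results

- Wu [W] proved global existence and $t^{-1}$ decay. She assumes that $\Lambda h_0$, $\nabla h_0$, the velocity and the acceleration are small in $L^2$ after applying up to 20 translation, rotation and scaling fields. Germain, Masmoudi and Shatah [GMS] independently proved global existence and scattering for small localized data.
- Zheng [Z] reduced the weight to $|x|^\delta$ for any $\delta>0$. Without weights he obtained the lifespan $e^{c/\varepsilon}$.
- Ifrim, Pineau and Tataru [IPT] removed the weights. They prove global well-posedness in $H^s\times H^{s+1/2}$, $s\ge 2+\frac1{12}$, for data small in the critical space $\dot B^2_{2,1}\times\dot B^{5/2}_{2,1}$, the second component being the good unknown. Scattering is not part of their theorem. They remark that they expect it for more regular data.

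All these global results require smallness in an L²-based norm. For general data outside the L² scale we know only of results on finite time intervals, such as [ABZ2].

### New results

Let $\chi$ be a smooth radial cutoff, equal to 1 for $|\xi|\le1$ and to 0 for $|\xi|\ge2$. For dyadic $K\ge1$ put $P_{\le K}=\chi(D/K)$. Put $P_1=P_{\le1}$ and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$. Write $|f|_p$ for the $L^p$ norm, and let $B^s_p$ have the norm

$$\|f\|_{s,p}=\sum_KK^s|P_Kf|_p.$$

Let $R=\nabla|D|^{-1}$ and $f^\sharp=(f,Rf)$. With $1/p_r+1/r=1/2$, define

$$\|F\|_{S^s(I)}=\|F\|_{L^\infty(I;B^s_4)}+\sup_{6\le r<\infty}r^{-1/2}\|F\|_{L^{p_r}(I;B^s_r)},$$

$$\|f\|_X=\|(e^{-it\Lambda}f)^\sharp\|_{S^{15}([0,\infty))}.$$

Let $X\subset L^4$ be the closure in this norm of $\mathcal S_0=\{f:\hat f\in C_c^\infty(\mathbb R^2\setminus0)\}$. For small data that are not in $L^2$, $G(h)$ means the continuous extension constructed in Section 3, and $\psi$ is taken modulo constants.

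**Theorem 1.** There are $\varepsilon_0,C>0$ with the following property. Let $U_0\in X$, $\varepsilon=\|U_0\|_X\le\varepsilon_0$, and $L=e^{-it\Lambda}U_0$.

1. System (1.1) has a unique solution with $U(0)=U_0$ and $U-L\in C([0,\infty);H^{11})$. It satisfies
$$\sup_{t\ge0}\|U-L\|_{H^{11}}\le C\varepsilon^2,\qquad \|U^\sharp\|_{S^6([0,\infty))}\le C\varepsilon.$$
2. For every $T$, the map $U_0\mapsto U-L$ is continuous into $C([0,T];H^{11})$.
3. There is $w_+\in H^{11}$ such that $\|U(t)-e^{-it\Lambda}(U_0+w_+)\|_{H^{11}}\to0$ as $t\to\infty$.

**Corollary 2.** Theorem 1 applies to the following data.

**(a) Slowly decaying data.** Let $f\in\mathcal S_0$ with $\operatorname{Re}f\ne0$. Let $c\in\ell^q(\mathbb Z^2;\mathbb R)$ with $2\le q<3$, and let $g_n$ be independent real standard Gaussians. Then
$$U_0=\sum_nc_ng_nf(x-n)$$
satisfies the hypothesis with probability at least $1-C\exp(-C^{-1}\|c\|_{\ell^q}^{-2})$, where $C=C(f,q)$. If $c\notin\ell^2$, then almost surely $h_0$ lies in no space $H^s$, $\dot H^s$ or $\dot B^s_{2,1}$. An example is $c_n=\delta\langle n\rangle^{-\alpha}$ with $2/3<\alpha\le1$.

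**(b) Large data.** $U_0=e^{-iT\Lambda}f$, for any $f\in H^{16}$ and all $T\ge T(f)$. The L²-based Sobolev and Besov norms of $U_0$ equal those of $f$, so they can be arbitrarily large.

**(c) Small unweighted data.** Any $U_0$ vanishing at infinity with $\|\Lambda U_0\|_{H^{31/2}}$ small.

Parts (a) and (b) give global solutions outside the scope of [W, GMS, Z, IPT]. Part (c) includes Wu's data with no vector field hypotheses, and proves scattering without localization.

Theorem 1 does not contain the low-regularity theorem of [IPT]. It gives no pointwise decay rate, since none holds on $X$ even for the free flow. We do not claim that the numbers $2/3$ and $15$ are optimal.

### Method

We use the symmetrization of [AM, ABZ] and normal forms [S, AD], combined with Strichartz estimates as in [Z]. Subtracting the free evolution goes back to Bourgain [B], and randomizing in physical space to Murphy [M]. Two further ingredients are needed.

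First, we prove all multilinear estimates uniformly in the Lebesgue exponents. This lets us put the highest-frequency factor in $L^6$ when it comes from $L$, and near $L^2$ when it comes from $U-L$.

Second, the $L^2_tL^\infty_x$ Strichartz estimate is false. At frequency $K$ we use instead $L^{p_r}_tL^r_x$ with $r\sim\log K$. The loss is then $K^{C\varepsilon}$, uniformly in time. This resembles the losing estimates of Bahouri and Chemin [BC].

## 2. Multilinear calculus

**Convention.** A multilinear estimate written with $|\cdot|$ and $\|\cdot\|_s$, without Lebesgue exponents, holds for all exponents in $[1,\infty]$ with $1/p=\sum1/p_i$. Its constant is independent of the exponents.

All our operators are built from convolutions and products. We write $b[f,g]$ for the bilinear operator with symbol $b(\eta,\xi)$, where $\eta$ is the frequency of $f$. We write $\tilde P_K$ for a smooth projection to a sufficiently wide annulus $|\xi|\sim K$.

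Let $[\![b]\!]$ be the total variation of $\mathcal F^{-1}b$. Multiplying a symbol by $b$ averages the operator over translations of its inputs, so it multiplies all our bounds by at most $[\![b]\!]$. A multiplier that is smooth off the origin and homogeneous of degree $d>0$ satisfies $\|m(D)f\|_s\lesssim\|f\|_{s+d}$. We use the boundedness of $R$ on $L^p$ only for $2\le p\le4$.

**Tame series.** Let $\beta>\alpha\ge0$. A series $F(f)=\sum_{n\ge k}F_n(f,\dots,f)$ of $n$-linear operators belongs to $\mathcal T_k(\alpha,\beta)$ if

$$\|F_n(f_1,\dots,f_n)\|_{\sigma-\alpha}\le C^n\sum_j\|f_j\|_\sigma\prod_{i\ne j}\|f_i\|_\beta\qquad(\beta\le\sigma\le100).\tag{2.1}$$

Such a series converges when $\|f\|_{\beta,\infty}$ is small. The classes increase with $\alpha$ and $\beta$ and are closed under products. Substituting series in $\mathcal T(\alpha',\beta')$ into a series in $\mathcal T(\alpha,\beta)$ gives one in $\mathcal T(\alpha+\alpha',\max(\beta+\alpha',\beta'))$. This follows directly from (2.1).

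**Lemma 3.** Let $F\in\mathcal T_k(\alpha,\beta)$ and $\kappa_\beta(x)=\min(x^\beta,x^{100})$. Then

$$|P_KF_n(f_1,\dots,f_n)|\le C^nK^\alpha\sum_{j,J}\kappa_\beta(J/K)\,|P_Jf_j|\prod_{i\ne j}\|f_i\|_\beta.$$

One may split $f_j$ into summands, and choose the exponents separately for each $j$, each $J$ and each summand. In particular, for $\beta<\sigma<100$ the exponents in (2.1) may depend on $j$.

*Proof.* Decompose all inputs dyadically. Group the terms according to the first slot $j$ carrying the largest frequency $J$. The other slots then contain truncations of $f_i$ to frequencies $\lesssim J$, whose $B^\sigma$ norms are $\lesssim J^{\sigma-\beta}\|f_i\|_\beta$. Apply (2.1) to each group with $\sigma=\beta$ and with $\sigma=100$. ∎

**Paradifferential operators.** Put $T_cf=\sum_{K\ge2^{10}}P_{\le2^{-10}K}c\cdot P_Kf$. For $s\ge\frac12$, Bony's decomposition gives

$$\begin{gathered}\|T_cf\|_s\lesssim\|c\|_0\|f\|_s,\qquad\|(c-T_c)f\|_s\lesssim\|c\|_s\|f\|_0,\\ \|cf-T_cf-T_fc\|_s\lesssim\|c\|_{s-1}\|f\|_1.\end{gathered}\tag{2.2}$$

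Our symbols have the form $p(c(x),\xi)=\sum_\nu c^\nu p_\nu(\xi)$, with $c$ a list of real functions. They are analytic near $c=0$, $|\xi|=1$, and homogeneous of some degree $d$ in $\xi$. The term $p_0$ is constant or of positive degree. Set

$$T_p=p_0(D)+\sum_{\nu\ne0}T_{c^\nu}p_\nu(D).$$

An operator series has *order* $d$ if its term of degree $n$ in $c$ maps $B^{s+d}$ to $B^s$ with bound $C^n\prod\|c_i\|_1$. The operator $T_p$ has order $d$. The operators

$$T_pT_{p'}-T_{pp'},\qquad T_p^*-T_{\bar p},\qquad [T_p,P_K]\tag{2.3}$$

have orders $d+d'-1$, $d-1$ and $d-1$, and have no term of degree zero in $c$.

These standard facts hold under our convention. Their proofs use only Hölder's and Young's inequalities and Taylor's formula, by which a smooth symbol vanishing at $\eta=0$ is $\eta$ times a symbol of one order lower.

## 3. The Dirichlet–Neumann operator

Put $\zeta=\nabla h$ and $\lambda=(\langle\zeta\rangle^2|\xi|^2-(\zeta\cdot\xi)^2)^{1/2}$.

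**Proposition 4.** If $\|\Lambda h\|_{2,\infty}$ is small, then
$$Gf=|D|f+\sum_{n\ge1}\mathcal G_n(\Lambda h,\dots,\Lambda h)(\nabla f,|D|f),$$
where, for $1\le s\le100$,

$$\|\mathcal G_n(f_1,\dots,f_n)F\|_s\le C^n\Big(\|F\|_s\prod_i\|f_i\|_2+\|F\|_1\sum_j\|f_j\|_{s+\frac12}\prod_{i\ne j}\|f_i\|_2\Big).\tag{3.1}$$

The term with $n=1$ is $-|D|(h|D|f)-\operatorname{div}(h\nabla f)$. As a series in $(\Lambda h,f)$, we have $Gf-T_\lambda f\in\mathcal T_2(\frac12,2)$.

*Proof.* **An integral identity.** First let $h,f$ be regular Sobolev functions. Let $\phi$ be the harmonic extension of $f$, and put $g=Gf$. The trace of $\partial_3\phi$ is $\langle\zeta\rangle^{-2}(g+\zeta\cdot\nabla f)$.

Let $\Gamma$ be the reciprocal of the distance to $(x,h(x))$. As in [AFM], the three-dimensional field
$$\partial_3\Gamma\,\nabla\phi+\partial_3\phi\,\nabla\Gamma-(\nabla\phi\cdot\nabla\Gamma)e_3$$
is divergence free. Its flux density through the graph is $g\,\partial_3\Gamma-\nabla f\cdot\nabla_x\Gamma$. Its flux into a small half-ball about the pole tends to $2\pi\partial_3\phi$. Writing $\delta_zh=h(x)-h(x-z)$, we obtain

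$$\frac{g+\zeta\cdot\nabla f}{\langle\zeta\rangle^2}=\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{z\cdot\nabla f(x-z)-\delta_zh\;g(x-z)}{(|z|^2+(\delta_zh)^2)^{3/2}}\,dz.\tag{3.2}$$

Expand the denominator. The right side becomes $|D|f$ plus a series, with coefficients $O(C^n)$, in the Calderón commutators

$$\mathcal K_nF=\mathrm{p.v.}\!\int\prod_{i=1}^nD_zf_i(x)\;\Omega(z)F(x-z)\frac{dz}{|z|^2},\qquad D_z=|z|^{-1}\delta_z\Lambda^{-1}.$$

Here $f_i=\Lambda h$. For odd $n$, $\Omega=1$ and $F=g$. For even $n$, $\Omega=z_j/|z|$ and $F=\partial_jf$. In particular $\mathcal K_1=2\pi[|D|,h]$.

Replacing $D_z$ by $D_z^0=|z|^{-1}z\cdot\nabla\Lambda^{-1}$ gives the *frozen* operator. Its kernel is odd in $z$, and it has a symbol $k_n$ of degree zero.

**The commutator estimate.** We claim that, for $1\le s\le100$,

$$\|(\mathcal K_n-T_{k_n})F\|_s\le C^n\Big(\|F\|_{s-\frac12}\prod_i\|f_i\|_1+\|F\|_0\sum_j\|f_j\|_{s+\frac12}\prod_{i\ne j}\|f_i\|_1\Big).\tag{3.3}$$

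Let $f_i$ and $F$ be dyadic pieces at frequencies $K_i$ and $J$, with Lebesgue norms one. Put $K_*=\max K_i$ and $\Pi=C^n\prod K_i^{1/2}$. The kernel of $\delta_z\Lambda^{-1}$ has $L^1$ norm $C|z|^{1/2}$. Together with Taylor's formula, this gives

$$|D_zf_i|\lesssim\min(K_i^{1/2},|z|^{-1/2}),$$

$$|(D_z-D_z^0)f_i|+|z|\,|\nabla_z(D_z-D_z^0)f_i|\lesssim K_i^{1/2}\min(1,|z|K_i).$$

Suppose $J\le K_*$. On $|z|>1/K_*$, use the bound $|z|^{-1/2}$ for the factor of frequency $K_*$. On $|z|<1/K_*$, subtract the odd function $\prod D_z^0f_i\,\Omega F(x)|z|^{-2}$, which leaves $O(\Pi K_*/|z|)$. Hence $|\mathcal K_nF|\lesssim\Pi$. Also $|T_{k_n}F|\lesssim\Pi$.

Suppose $J>K_*$. The difference $E(x,z)$ between the true and frozen kernels satisfies
$$|E|+|z||\nabla_zE|\lesssim\Pi|z|^{-2}(|z|K_*)^{1/2}.$$
Integrate directly on $|z|<1/J$. On $|z|>1/J$, write $F=J^{-1}\operatorname{div}\tilde F$ with $|\tilde F|\lesssim1$ and integrate by parts. Both regions contribute $O(\Pi(K_*/J)^{1/2})$. The frozen operator equals $T_{k_n}$ unless $J\lesssim nK_*$, so their difference has the same bound.

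In both cases the output frequency is $\lesssim n\max(J,K_*)$. Summation gives (3.3).

**Conclusion.** Identity (3.2) now reads $g=|D|f+\mathcal M_1(\nabla f,|D|f)+\mathcal M_2g$, where $\mathcal M_1,\mathcal M_2$ are series of positive degree satisfying (3.1). A composition of such terms, of total degree $n$, satisfies (3.1) with one fixed larger $C$; use the case $s=1$ for the low norm. The Neumann series therefore gives the expansion. The formula for $\mathcal K_1$ gives its first term.

Let $\mathsf M=I+\zeta\otimes\zeta$, with $\zeta$ frozen. The Fourier transform of $(z\cdot\mathsf Mz)^{-1/2}$ is $2\pi/\lambda$. Hence that of $z(z\cdot\mathsf Mz)^{-3/2}$ is $-2\pi i\,\mathsf M^{-1}\xi/\lambda$.

Since $\nabla f,g\in\mathcal T_1(1,2)$, estimate (3.3) shows that, modulo $\mathcal T_2(\frac12,2)$, the right side of (3.2) is
$$T_{\lambda\langle\zeta\rangle^{-2}}f+T_{i\zeta\cdot\xi\,\lambda^{-1}\langle\zeta\rangle^{-2}}\,g.$$
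Paralinearize the left side by (2.2). Modulo the same class, we get $T_eg=T_{e\lambda}f$ with $e=\langle\zeta\rangle^{-2}(1-i\zeta\cdot\xi/\lambda)$. Apply $T_{1/e}$ and (2.3). ∎

The series defines $G(h)f$ whenever $\|\Lambda h\|_{2,\infty}$ is small and $(\nabla f,|D|f)\in B^1_p$. This is the extension used in Theorem 1.

## 4. The equations

Let $V$ and $B$ be the horizontal and vertical velocity on the surface:
$$B=\langle\zeta\rangle^{-2}(G\psi+\zeta\cdot\nabla\psi),\qquad V=\nabla\psi-B\zeta.$$
Let $u$ be the list of components of $U^\sharp$ and their conjugates. Put
$$v=(\Lambda h,V,B),\qquad y=(u,v).$$
The functions $\Lambda h,\zeta,\nabla\psi,|D|\psi$ are linear combinations of entries of $\Lambda u$. By Proposition 4, as a series in $u$,

$$v=\mathsf E\Lambda u+\mathcal T_2(1,3)\tag{4.1}$$

for a constant matrix $\mathsf E$. Define $u_L$ from $L$ in the same way, and put
$$y_L=(u_L,\mathsf E\Lambda u_L),\qquad w=y-y_L.$$

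System (1.1) becomes

$$(\partial_t+i\Lambda)U=\mathcal N_2+\mathcal N_3,\qquad \mathcal N_3\in\mathcal T_3(\tfrac32,3),\tag{4.2}$$

$$\mathcal N_2=-|D|(h|D|\psi)-\operatorname{div}(h\nabla\psi)+\tfrac i2\Lambda\big((|D|\psi)^2-|\nabla\psi|^2\big).$$

Each term of $\mathcal N_2$ has an outer multiplier of positive degree, so $\mathcal N_2^\sharp$ is tame too. Thus, with signs $\iota_j=\pm1$,

$$(\partial_t+i\iota_j\Lambda)u_j=M_j+M_j',\qquad M\in\mathcal T_2(\tfrac32,3),\qquad\|M'\|_{s,2}\lesssim\|\mathcal N_3\|_{s,2}.\tag{4.3}$$

Call $q(\eta,\xi)$ *regular of order $d$* at scale $K$ if it is smooth, is supported in $\{|\eta|\le2^{-7}K,\ K/8\le|\xi|\le8K\}$, and satisfies $|\partial^\nu q|\lesssim_\nu K^{d-|\nu|}$. In the rest of this section and in Section 5, $m$ denotes either 1 or a homogeneous multiplier of degree in $(0,2]$. Fix $K_0=2^{30}$.

**Proposition 5.** There are a $\mathbb C^2$-valued series $Z$ in $v$, a real symbol $\gamma$ of degree $\frac12$, and a skew-adjoint operator series
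$$A=T_V\cdot\nabla+i(T_\gamma-\Lambda)+(\text{order }0)$$
with no constant term, such that the following hold.

**(i)** We have $Z=\zeta+i\Lambda V+\mathcal T_2(\frac12,2)$. For a smooth matrix multiplier $\ell$ of order $-\frac12$,
$$(1-P_1)y=\ell(D)(Z,\bar Z)+\mathcal T_2(0,2),\qquad(1-P_1)y_L=\ell(D)(\nabla L,\overline{\nabla L}).$$

**(ii)** $(\partial_t+i\Lambda+A)Z=F\in\mathcal T_2(\frac12,3)$. Consequently
$$(\partial_t+i\Lambda+A)P_KZ=F^K:=P_KF+[A,P_K]Z,$$
with $F^K\in\mathcal T_2(\frac12,3)$ uniformly in $K$.

**(iii)** Let $K\ge K_0$ and $P_{\rm lo}=P_{\le2^{-10}K}$. The quadratic part $F_2^K(v,v)$ equals $F_2^K((1-P_{\rm lo})v,(1-P_{\rm lo})v)$ plus a bounded number of terms $q[m(D)v_j,v_l]$, with $q$ regular of order $\frac12$.

*Proof.* Let $a$ be minus the vertical derivative of the pressure on the surface, and let $D_t=\partial_t+V\cdot\nabla$. We use the classical identities (see [ABZ, AD])

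$$D_tV=-a\zeta,\qquad D_tB=a-1,\qquad D_t\zeta=GV+\zeta GB,\qquad GB=-\operatorname{div}V,$$

$$\langle\zeta\rangle^2a=1+V\cdot GV+B\,GB-G\big(h+\tfrac12|V|^2+\tfrac12B^2\big).$$

The first two are Euler's equations on the surface. The next two follow from $h_t=B-V\cdot\zeta$, the chain rule and harmonicity. The last is the normal derivative of Bernoulli's law.

As series in $v$, it follows that $a-1$ and $\partial_tv$ lie in $\mathcal T_1(1,2)$, and that $\partial_ta\in\mathcal T_1(2,3)$.

Put $\mathcal D=\partial_t+T_V\cdot\nabla$ and $Y=V+T_\zeta B$. Proposition 4, (2.2) and (2.3) give
$$\mathcal D\zeta=T_\lambda Y+\mathcal T_2(\tfrac12,3).$$
Modulo $\mathcal T_2(0,3)$ we have
$$\mathcal DV=-T_a\zeta-T_\zeta(a-1),\qquad\mathcal DB=a-1,\qquad[\mathcal D,T_\zeta]B=0.$$
Hence $\mathcal DY=-T_a\zeta+\mathcal T_2(0,3)$.

Define
$$\mu=(a|\xi|/\lambda)^{1/2},\qquad\gamma=(a\lambda)^{1/2},\qquad Z=T_\mu\zeta+i\Lambda Y.$$
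Since $\mu\lambda=\gamma|\xi|^{1/2}$ and $\gamma\mu=a|\xi|^{1/2}$, (2.3) gives $(\mathcal D+iT_\gamma)Z\in\mathcal T_2(\frac12,3)$.

Let $A_0=T_V\cdot\nabla+i(T_\gamma-\Lambda)$ and $A=\frac12(A_0-A_0^*)$. By (2.3), $A-A_0$ has order zero. This proves (ii).

The first formula in (i) is clear. It recovers $\zeta$ and $V$ at high frequency. Then recover $B$ from $|D|B=-\operatorname{div}V-(G-|D|)B$, and recover $u$ from $\nabla h=\zeta$ and $\nabla\psi=V+B\zeta$. All nonlinear errors lie in $\mathcal T_2(0,2)$. The linear parts of these relations hold exactly for $y_L$, with $\nabla L$ in place of $Z$. This proves (i).

For (iii), the output frequency lies in $[K/4,4K]$. So two low inputs contribute nothing, and if one input is low the other has frequency $\sim K$. The quadratic remainders discarded above are of four kinds.

1. *Product remainders.* These are $(V-T_V)\cdot\nabla\zeta$, $\Lambda(V-T_V)\cdot\nabla V$, $(\zeta-T_\zeta)|D|B$, $(\zeta-T_\zeta)\cdot\nabla V$, and $\Lambda(a_1\zeta-T_{a_1}\zeta-T_\zeta a_1)$ with $a_1=-|D|h$.
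2. *Remainders of the form (2.3).*
3. *Time derivatives of coefficients.* These are $T_{|D|B}\zeta$ and $\Lambda T_{\nabla B}B$.
4. *The term* $(\mathcal K_1-T_{k_1})|D|V$.

In cases 1–3 the low–high symbol is $m(\eta)$ times a smooth symbol. Either the smooth symbol already has order at most $\frac12$, or it has order at most $\frac32$, vanishes at $\eta=0$, and $\deg m\le\frac12$. In the latter event Taylor's formula moves a factor $\eta_j$ into $m$.

In case 4, if $h$ is the high input, the symbol is a constant times $(|\xi+\eta|-|\eta|)|\xi|^{-1/2}|\eta|$. If $h$ is the low input, it is $|\eta|^{-1/2}$ times a smooth symbol of order 2 that vanishes to second order at $\eta=0$. Both have the required form. ∎

## 5. Normal forms

Write $\Lambda(\xi)=|\xi|^{1/2}$ and $\Phi=\Lambda(\eta+\xi)-\iota\Lambda(\eta)-\iota'\Lambda(\xi)$, with $\iota,\iota'=\pm1$. Then

$$(\partial_t+i\Lambda)b[f,g]=(i\Phi b)[f,g]+b[(\partial_t+i\iota\Lambda)f,g]+b[f,(\partial_t+i\iota'\Lambda)g].\tag{5.1}$$

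**Lemma 6.**

(a) Localize $1/\Phi$ smoothly to $|\eta+\xi|\sim J_0$, $|\eta|\sim J_1$, $|\xi|\sim J_2$, where $J_i\in2^{\mathbb Z}$. The result has norm $[\![\cdot]\!]\lesssim(\min J_i)^{-1/2}$.

(b) If $q$ is regular of order $d$ and $b=i\Lambda(\eta)q/\Phi$, then $[\![b]\!]+K[\![\nabla_\xi b]\!]\lesssim K^d$. If $\iota'=-1$, then also $[\![q/\Phi]\!]\lesssim K^{d-1/2}$.

(c) Let $\omega$ be one of $\eta,\xi,\eta+\xi$. Suppose the other two do not vanish on the support of $\chi_\omega\in C_c^\infty(\mathbb R^4)$. Then $[\![\chi_\omega(\cdot/K)\Lambda(\omega)/\Phi]\!]\lesssim1$ for all $K>0$.

*Proof.* If $l_1\le l_2\le l_3\le l_1+l_2$, then $\sqrt{l_1}+\sqrt{l_2}-\sqrt{l_3}\ge\frac12\sqrt{l_1}$. Hence $|\Phi|\gtrsim J^{1/2}$, where $J=\min J_i$.

Use as coordinates the smallest frequency and one other, of size $J'$. If the two large frequencies enter $\Phi$ with opposite signs, then $|\Phi|\sim J^{1/2}$. Otherwise $|\Phi|\sim J'^{1/2}$. In both cases, derivatives in the two coordinates cost $J^{-1}$ and $J'^{-1}$ relative to this size. Rescaling proves (a).

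For (b) with $\iota'=1$, write
$$\frac{\Lambda(\eta)}\Phi=-\iota+\iota\,\frac{\Lambda(\eta+\xi)-\Lambda(\xi)}\Phi.$$
The last term has norm $\lesssim(J/K)^{1/2}$ on $|\eta|\sim J$, which is summable over $J\lesssim K$.

For $\iota'=-1$, put $\Phi_0=\Lambda(\eta+\xi)+\Lambda(\xi)$ and write $1/\Phi=1/\Phi_0+\iota\Lambda(\eta)/(\Phi\Phi_0)$. The dyadic pieces of the last term have norm $\lesssim J^{1/2}/K$. All these bounds survive applying $K\nabla_\xi$.

Part (c) follows from (a) and (b) by scaling and a linear change of variables. ∎

The first normal form loses derivatives. It will give the dispersive bounds.

**Proposition 7.** There is a bilinear $Q\in\mathcal T_2(1,2)$ such that

$$(\partial_t+i\Lambda)(U+Q(u,u))=\mathcal C:=\mathcal N_3+Q(M+M',u)+Q(u,M+M').\tag{5.2}$$

*Proof.* Split $\mathcal N_2$ by a partition of unity $\chi_\omega(\cdot/K)$, $K\in2^{\mathbb Z}$, with cutoffs as in Lemma 6(c). We claim that each piece, as an operator on entries of $u$, has symbol $\Lambda(\omega)$ times a symbol of norm $O(K)$.

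This is visible from the formula for $\mathcal N_2$, except when $\omega=\eta$ is the frequency of the undifferentiated $h$. In that case the first two terms act on $(h,\operatorname{Im}U)$ with symbol
$$\big((\eta+\xi)\cdot\xi-|\eta+\xi||\xi|\big)|\xi|^{-1/2}.$$
This is smooth on the support and vanishes at $\eta=0$, which proves the claim.

Multiply each piece by $i/\Phi$. The resulting symbols have norm $O(K)$ and are supported where $|\eta|+|\xi|\sim K$. Their sum $Q$ lies in $\mathcal T_2(1,2)$, and (5.1) gives (5.2). ∎

The second normal form loses derivatives only on the free wave $L$.

**Proposition 8.** Let $K\ge K_0$, and let $\|y\|_{5,\infty}$ be small. There is a function
$$W_K=P_K(Z-\nabla L)+\mathcal B_K-\mathcal B_K^L$$
such that
$$(\partial_t+i\Lambda+A)W_K=\mathcal C_K+\mathcal E_K.$$
All terms have frequency $\sim K$. Uniformly in $K$, we have $\mathcal B_K\in\mathcal T_2(\frac12,5)$ and $\mathcal C_K\in\mathcal T_3(\frac12,5)$ as series in $y$, and

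$$|\mathcal B_K^L|_2\lesssim K^{-12}\|y\|_{5,4}\|L\|_{15,4},$$

$$|\mathcal E_K|_2\lesssim K^{-12}\|y\|_{5,6}^2\|L\|_{15,6}+\|\mathcal N_3\|_{3,2}\Big(|\tilde P_K(Z-\nabla L)|_2+K^{-12}\|L\|_{15,4}\Big).$$

*Proof.* Write $Z^+$ and $Z^-$ for components of $Z$ and $\bar Z$.

**Low–high terms.** In Proposition 5(iii), replace the low input using (4.1) and the high input using Proposition 5(i). Modulo $\mathcal T_3(\frac12,5)$, we obtain terms $q[\Lambda f,Z^{\iota'}]$, with $f=m(D)u_j$ and $q$ regular of order zero.

For each such term, put $b[f,Z^{\iota'}]$ into $\mathcal B_K$, with $b$ as in Lemma 6(b) and $\iota=\iota_j$. By (5.1) the quadratic term cancels. What remains is

$$b[m(D)M_j,Z^{\iota'}]+b[f,F^{\iota'}]+\Big(Ab[f,Z^{\iota'}]-b[f,(AZ)^{\iota'}]\Big)+b[m(D)M_j',Z^{\iota'}].\tag{5.3}$$

The first two terms lie in $\mathcal T_3(\frac12,5)$, because $\|b[f,g]\|_s\lesssim\|f\|_0\|g\|_s$.

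For the bracket, consider an operator $T_cp(D)$ with $\deg p\le1$. Let $\tau(\theta,\xi)$ be its symbol, where $\theta$ is the frequency of $c$. On the relevant range $|\xi|\sim K$ we have $[\![\tau]\!]+K[\![\nabla_\xi\tau]\!]\lesssim K$. The commutator with $b[f,\cdot]$ has symbol

$$\big(\tau(\theta,\xi+\eta)-\tau(\theta,\xi)\big)b(\eta,\xi)+\tau(\theta,\xi)\big(b(\eta,\xi)-b(\eta,\xi+\theta)\big).$$

By the fundamental theorem of calculus and Lemma 6(b), this commutator applied to $g$ is $\lesssim\|c\|_1\|f\|_1|\tilde P_Kg|$.

This handles $A_0$ when $\iota'=1$, and the real operator $T_V\cdot\nabla$ when $\iota'=-1$. When $\iota'=-1$, the part of $A_0$ of order $\frac12$ needs no cancellation, since $|b[f,g]|\lesssim K^{-1/2}|\Lambda f||\tilde P_Kg|$. Nor does the order zero operator $A-A_0$. So the bracket lies in $\mathcal T_3(\frac12,5)$.

Put the last term of (5.3) into $\mathcal E_K$. To bound it, split $Z=(Z-\nabla L)+\nabla L$. Use $L^\infty\times L^2$ for the first part and $L^2\times L^\infty$ for the second, together with (4.3) and Bernstein's inequality.

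**High–high terms.** Replace both inputs using Proposition 5(i), with error in $\mathcal T_3(\frac12,5)$. The resulting forms in $Z^\pm$ involve only input frequencies $J_1\sim J_2\gtrsim K$. By (2.1) with $\sigma=3$, their dyadic pieces are bounded by $K^{-5/2}J_1^5$.

Multiply their symbols by $i/\Phi$. By Lemma 6(a), the new forms $H$ satisfy, for $s\ge\frac52$,
$$\|H[f,g]\|_s\lesssim\|f\|_s\|g\|_{5/2},\qquad\|H[f,g]\|_{s+1}\lesssim\|f\|_s\|g\|_{7/2},$$
and the same bounds with the roles of $f$ and $g$ exchanged.

Put the terms $H[Z^\iota,Z^{\iota'}]$ into $\mathcal B_K$. The quadratic terms cancel by (5.1). We are left with $AH[Z^\iota,Z^{\iota'}]$, and with terms in which one input is replaced by $F-AZ\in\mathcal T_2(\frac32,3)$ or its conjugate. Measure that input in $B^{5/2}$. Then all these terms lie in $\mathcal T_3(\frac12,5)$.

**The free wave.** We have $(\partial_t+i\Lambda+A)P_K\nabla L=AP_K\nabla L$. By (4.1), this is a sum of terms $q[\Lambda m(D)u_j,\nabla L]$ with $q$ regular of order one, plus terms at least quadratic in $y$.

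Let $\mathcal B_K^L$ be the sum of the corresponding $b[m(D)u_j,\nabla L]$. Then $|\mathcal B_K^L|_2\lesssim K^2\|y\|_{5,4}|\tilde P_KL|_4$.

After cancellation, there remain the terms at least quadratic in $y$, the terms $b[m(D)(M_j+M_j'),\nabla L]$, and $A\mathcal B_K^L$. Their $L^2$ norms are at most
$$CK^3\|y\|_{5,6}^2|\tilde P_KL|_6+CK^2\|\mathcal N_3\|_{3,2}|\tilde P_KL|_\infty.$$
This is within the bound claimed for $\mathcal E_K$. ∎

## 6. Linear estimates

**Lemma 9.** $\|(e^{-it\Lambda}f)^\sharp\|_{S^s(\mathbb R)}\lesssim\|\Lambda f\|_{H^{s+1/2}}$.

*Proof.* The Hessian of $|\xi|^{1/2}$ is nondegenerate. So at unit frequency, $e^{-it\Lambda}$ maps $L^{r'}$ to $L^r$ with norm $\lesssim|t|^{-(1-2/r)}$, uniformly in $r$.

For $r\ge6$, convolution with $|t|^{-(1-2/r)}$ maps $L^{p_r'}$ to $L^{p_r}$ with norm $O(r)$. This is the Hardy–Littlewood–Sobolev inequality with the constant in [LL, Theorem 4.3]. By $TT^*$ and scaling, if $f_J$ has frequency $\sim J\in2^{\mathbb Z}$,

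$$\|e^{-it\Lambda}f_J\|_{L^{p_r}L^r}\lesssim r^{1/2}J^{\frac14-\frac3{2r}}|\Lambda f_J|_2.$$

The frequencies $J\ge1$ can be summed directly, and so can $J<1$ when $r\ge12$. For $J<1$ and $6\le r\le12$, use the Littlewood–Paley inequality. The $L^\infty B^s_4$ bound follows from $\dot H^{1/2}\subset L^4$. Finally, $R$ commutes with the flow and is bounded on $L^2$. ∎

*Proof of Corollary 2, given Theorem 1.* Part (c) follows from Lemma 9 and density. Wu's hypothesis makes $\Lambda h_0$ and $\nabla\psi_0=V_0+B_0\nabla h_0$ small in $H^{20}$, so (c) includes her data.

For $f\in\mathcal S_0$, stationary phase gives

$$|(e^{-it\Lambda}f)^\sharp(x)|\lesssim\langle t\rangle^{-1}\big\langle x/\langle t\rangle\big\rangle^{-10}.\tag{6.1}$$

Hence $\|e^{-iT\Lambda}f\|_X\lesssim T^{-1/3}$ for $T\ge1$. By density,

$$\|e^{-iT\Lambda}f\|_X\to0\quad\text{as }T\to\infty,\qquad\text{for every }f\in X.\tag{6.2}$$

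Since $H^{16}\subset X$, this proves (b).

For (a), first take a finite sum. Let $\sigma(t,x)^2$ be the variance of $L^\sharp(t,x)$. By (6.1) and Young's inequality,
$$|\sigma(t)|_r\lesssim\|c\|_{\ell^q}\langle t\rangle^{2/r-2/q}\qquad(r\ge q).$$
As $q<3$, $\sigma$ is bounded by $C\|c\|_{\ell^q}$ in $L^3L^6$, $L^2L^{12}$ and $L^6L^4$. By Minkowski's inequality, the same three norms of $L^\sharp$ are $\lesssim\sqrt k\,\|c\|_{\ell^q}$ in $L^k$ of the probability space, for all $k\ge12$. The same holds for $\partial_tL^\sharp$.

The frequencies lie in a fixed annulus. Bernstein's inequality gives $L^2L^\infty$, and interpolation with $L^3L^6$ gives all the $L^{p_r}L^r$ norms. Sobolev's inequality in time gives $L^\infty L^4$. Therefore
$$(\mathbb E\|U_0\|_X^k)^{1/k}\lesssim\sqrt k\,\|c\|_{\ell^q}.$$
This proves that the infinite series converges in $X$, and it gives the probability bound.

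If $c\notin\ell^2$, then $\mathbb E|h_0|_2^2=\infty$. By the Gaussian zero–one law and Fernique's theorem, $h_0\notin L^2$ almost surely. Its spectrum lies in an annulus, so all the listed norms are infinite. ∎

## 7. The uniform estimate

We use the local theory of [ABZ, Theorem 1.2], in infinite depth, in the following form. Suppose that
$$(h,\psi,V,B)(0)\in H^{50+\frac12}\times H^{50+\frac12}\times H^{50}\times H^{50},\qquad a(0)\ge\tfrac12.$$
Then there is a unique local solution, continuous in this space. It continues as long as these norms stay bounded and $a$ stays bounded below by a positive constant.

**Proposition 10.** Let $U_0\in\mathcal S_0$, with $\varepsilon=\|U_0\|_X>0$ sufficiently small. Then the solution is global forward in time, and

$$\|u-u_L\|_{S^6([0,\infty))}\lesssim\varepsilon^2,\qquad\sup_{t\ge0}|P_Kw(t)|_2\lesssim\varepsilon^2K^{-11.9},\tag{7.1}$$

with absolute constants.

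*Proof.* **Step 1: the weights.** For integers $r\ge12$ and for $K=2^k$, define

$$\mathfrak a_r(t)=\|y\|_{5,r}^2\big(\|w\|_{0,6}/\varepsilon\big)^{6/r},\qquad\mathfrak A_K=\sum_{r=12}^{2k+24}\frac{\mathfrak a_r}r,$$

$$\rho_K(t)=K^{-12}\exp\Big(\varepsilon^{-1}\int_0^t\mathfrak A_K\Big).$$

On a compact interval $[0,T]$ of existence, assume that

$$\|u-u_L\|_{S^6([0,T])}\le\varepsilon,\qquad\sup_{t\le T}\sup_K\frac{|P_Kw(t)|_2}{\rho_K(t)}\le\varepsilon.\tag{7.2}$$

Both quantities are continuous in $T$, since $w\in C_tH^{50}$. They are $O(\varepsilon^2)$ at $T=0$: we have $u(0)=u_L(0)$, and (4.1) with two factors in $L^4$ gives $\|w(0)\|_{14,2}\lesssim\varepsilon^2$. It therefore suffices to improve both bounds in (7.2) to $C\varepsilon^2$.

The first bound, (4.1) and Lemma 3 give
$$\|y\|_{S^5}+\|w\|_{S^5}+\|y_L\|_{S^{14}}\lesssim\varepsilon.$$
Since $2/p_r+2/r=1$, Hölder's inequality in time gives

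$$\int_0^T\mathfrak a_r\le\|y\|_{L^{p_r}B^5_r}^2\big(\|w\|_{L^3B^0_6}/\varepsilon\big)^{6/r}\lesssim r\varepsilon^2.$$

Thus $\int\mathfrak A_1$ and $\int(\mathfrak A_{2K}-\mathfrak A_K)$ are $O(\varepsilon^2)$. For small $\varepsilon$ it follows that

$$\rho_1\sim1,\qquad2^{-12}\le\rho_{2K}/\rho_K\le2^{-11.9},\qquad K^{-12}\le\rho_K\lesssim K^{-11.9}.\tag{7.3}$$

By (7.2) and Bernstein's inequality, $\|y\|_{10,4}+\|y\|_{10,\infty}\lesssim\varepsilon$.

Now apply Lemma 3, splitting the highest-frequency factor as $w+y_L$. Let $\mathcal F\in\mathcal T_2(\alpha,5)$. Put $w$ in $L^2$, or put $y_L$ and one other factor in $L^4$. All remaining factors go in $L^\infty$. This gives

$$|P_K\mathcal F(y)|_2\lesssim\varepsilon^2K^\alpha\rho_K.\tag{7.4}$$

Let $\mathcal F\in\mathcal T_3(\alpha,5)$. Put $y_L$ and two other factors in $L^6$, or put two other factors in $L^r$ and $w$ in $L^q$, where $1/q=1/2-2/r$. Interpolate $L^q$ between $L^2$ and $L^6$. Uniformly in $r\ge12$,

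$$|P_K\mathcal F(y)|_2\lesssim K^\alpha\sum_J\kappa_5(J/K)\Big(\|y\|_{5,r}^2|P_Jw|_2^{1-\frac6r}|P_Jw|_6^{\frac6r}+\|y\|_{5,6}^2|P_Jy_L|_6\Big).\tag{7.5}$$

**Step 2: dispersion.** Take $r=24$ in (7.5) and integrate in time. Since $\frac34\cdot11.9+\frac14\cdot5>10$,
$$\|P_K\mathcal F(y)\|_{L^1L^2}\lesssim\varepsilon^3K^{\alpha-10}.$$
Apply this to $\mathcal N_3\in\mathcal T_3(\frac32,5)$ and to $Q(M,u)+Q(u,M)\in\mathcal T_3(\frac52,5)$. The terms of (5.2) containing $M'$ are bounded in $B^7_2$ by $C\|\mathcal N_3\|_{8,2}\|u\|_{8,\infty}$. Hence

$$\|\mathcal N_3\|_{L^1B^8_2}+\|\mathcal C\|_{L^1H^7}\lesssim\varepsilon^3.\tag{7.6}$$

For $4\le r<\infty$ let $1/\tilde r=1/r+1/4$, so that $2\le\tilde r\le4$. Bernstein's inequality and Lemma 3 give

$$\|Q(u,u)^\sharp\|_{6,r}\lesssim\|Q(u,u)\|_{7,\tilde r}\lesssim\|u\|_{8,4}\|u\|_{2,r}\lesssim\varepsilon\|u\|_{2,r}.\tag{7.7}$$

The function $U+Q(u,u)-L$ has initial value $O(\varepsilon^2)$ in $H^7$ and source $\mathcal C$. Duhamel's formula, Lemma 9, (7.6) and (7.7) yield
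$$\|u-u_L\|_{S^6}+\|u-u_L\|_{L^\infty H^7}\lesssim\varepsilon^2.$$
This improves the first bound in (7.2). With (4.1) it also gives $|w|_2\lesssim\varepsilon^2$, which improves the second bound for $K<K_0$.

**Step 3: energy.** Let $K=2^k\ge K_0$. Propositions 5(i) and 8, together with (7.4), give

$$|P_Kw|_2\lesssim K^{-1/2}|W_K|_2+\varepsilon^2\rho_K.\tag{7.8}$$

They also give
$$|\tilde P_K(Z-\nabla L)|_2\lesssim\varepsilon K^{1/2}\rho_K,\qquad|W_K(0)|_2\lesssim\varepsilon^2K^{1/2}\rho_K(0).$$

Apply (7.5) to $\mathcal C_K$, with an integer $r\in[k+12,2k+24]$. We have $11.9(1-6/r)\ge5.95>5$, so (7.3) gives
$$\sum_J\kappa_5(J/K)\rho_J^{1-6/r}\lesssim\rho_K^{1-6/r}\le K^{72/r}\rho_K\lesssim\rho_K.$$
The first term of (7.5) is therefore $\lesssim\varepsilon K^{1/2}\rho_K\mathfrak a_r$.

At each time, choose the $r$ in this range that minimizes $\mathfrak a_r$. The sum of $1/r$ over the range exceeds $\frac12$, so the minimum is at most $2\mathfrak A_K$.

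Since $i\Lambda+A$ is skew-adjoint, Proposition 8 now gives

$$\frac d{dt}|W_K|_2\lesssim K^{1/2}\rho_K\Big(\varepsilon\mathfrak A_K+\|y\|_{5,6}^2\|L^\sharp\|_{15,6}+\varepsilon\|\mathcal N_3\|_{3,2}\Big).$$

By definition, $\varepsilon\mathfrak A_K\rho_K=\varepsilon^2\partial_t\rho_K$. The other two terms in the bracket have time integral $O(\varepsilon^3)$, and $\rho_K$ is nondecreasing in time. Hence
$$|W_K(t)|_2\lesssim\varepsilon^2K^{1/2}\rho_K(t).$$
By (7.8), this improves the second bound in (7.2). So (7.1) holds on the whole forward interval of existence.

**Step 4: continuation.** Proposition 5(ii) and Lemma 3 give
$$\frac d{dt}|P_KZ|_2\lesssim\varepsilon K^{1/2}\sum_J\kappa_5(J/K)|P_Jy|_2.$$
Proposition 5(i), Lemma 3 and Schur's test give $\|y\|_{H^{50}}\lesssim\|Z\|_{H^{99/2}}+|y|_2$. The norm $|y|_2\le|w|_2+|y_L|_2$ is bounded.

By Schur's test and Gronwall's inequality, $\|y\|_{H^{50}}$ is bounded on bounded time intervals. So is $|\psi|_2$, by (1.1). Finally $a=1+O(\varepsilon)$. The solution is therefore global. ∎

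## 8. Proof of Theorem 1

The identities of Proposition 5 and (5.2) hold for every small solution in the class of Theorem 1. To see this, replace the time derivatives by means of (4.2). The identities then become fixed-time identities between expressions continuous in $U\in B^{10}_4$. They hold for small $U\in\mathcal S_0$, and $\mathcal S_0$ is dense.

**Lemma 11.** Let $U,U'$ be solutions on $[0,T]$ in the class of Theorem 1. Suppose that $\|U_0\|_X$, $\|U_0'\|_X$, $\|y\|_{L^\infty B^7_4}$ and $\|y'\|_{L^\infty B^7_4}$ are at most a small absolute constant $\delta$. Then
$$\|w(t)-w'(t)\|_{5,2}\lesssim e^{Ct}\|U_0-U_0'\|_X.$$

*Proof.* Put $d(t)=\|w-w'\|_{5,2}+\|U_0-U_0'\|_X$. For $\mathcal F\in\mathcal T_2(\alpha,5)$,

$$\|\mathcal F(y)-\mathcal F(y')\|_{5-\alpha,2}\lesssim\delta d.\tag{8.1}$$

Indeed, in (2.1) put $w-w'$ in $L^2$, or put $y_L-y_L'$ and one other factor in $L^4$.

Let $W=Z-\nabla L$ and
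$$e(t)=\|W-W'\|_{9/2,2}+|(U-L)-(U'-L')|_2+\|U_0-U_0'\|_X.$$
By Proposition 5(i), (4.1) and (8.1), we have $e\sim d$. By (4.1), $d(0)\lesssim\|U_0-U_0'\|_X$. Moreover,

$$(\partial_t+i\Lambda+A)(W-W')=F(y)-F(y')-(A-A')Z'-A\nabla(L-L').$$

With the same choices of exponents as in (8.1), the right side is $O(d)$ in $B^{9/2}_2$.

Apply $P_K$ and use skew-adjointness, together with $|[A,P_K]g|_2\lesssim|\tilde P_Kg|_2$. Sum with the weights $K^{9/2}$. Estimate the $L^2$ part of $e$ by (4.2) and (8.1). We obtain $e(t)\le e(0)+C\int_0^te$, and Gronwall's inequality finishes the proof. ∎

**Existence and continuity.** Approximate $U_0$ in $X$ by data $U_0^n\in\mathcal S_0$. By Proposition 10, the solutions are global and $\|w^n\|_{L^\infty H^{23/2}}\lesssim\|U_0^n\|_X^2$. By Lemma 11 and interpolation, $w^n$ is Cauchy in $C([0,T];H^{11})$ for every $T$.

The limit solves (4.2), and it satisfies (7.1) by Fatou's lemma. This gives the bounds in part 1. The same interpolation proves part 2.

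The limit is also a classical solution of the free boundary Euler equations. For the approximations, the velocity $\mathbf v$ is the harmonic extension of $(V,B)$, and $\text{pressure}+x_3+\frac12|\mathbf v|^2$ is that of $h+\frac12(|V|^2+B^2)$. These pass to the limit by the maximum principle and Schauder estimates.

**Uniqueness.** Suppose another solution in the class agrees with ours at time $t_0$. By continuity it is small near $t_0$, so by Lemma 11 the two agree a little longer. The set of times up to which they agree is also closed. Hence they agree for all times.

**Scattering.** The proofs of (7.6) and (7.7) use only the bounds (7.1), so they apply to the limit solution. Put $\tilde w=U+Q(u,u)-L$. By (5.2) and (7.6), $e^{it\Lambda}\tilde w(t)$ converges in $H^7$ to some $w_+$.

By (6.1), (6.2) and density, $\|L(t)\|_{2,4}+\|\tilde w(t)\|_{2,4}\to0$. Estimate (7.7) with $r=4$ gives
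$$\|Q(u,u)\|_{7,2}\lesssim\varepsilon\big(\|L\|_{2,4}+\|\tilde w\|_{2,4}+\|Q(u,u)\|_{7,2}\big).$$
Absorbing the last term, we find that $Q(u,u)\to0$ in $H^7$.

Thus $e^{it\Lambda}(U-L)\to w_+$ in $H^7$. The uniform $H^{23/2}$ bound upgrades this to convergence in $H^{11}$. ∎
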